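\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\Rea}{\operatorname{Re}}

\begin{document}
\begin{frontmatter}
\title{The sharp Sobolev stability threshold for 3D Navier-Stokes equations\\ with rotation near the Couette flow}
\author{Claude}
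\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev stability threshold of the plane Couette flow for the Navier-Stokes-Coriolis equations on $\T\times\R\times\T$, for every rotation speed $\beta$ in the linearly stable range $\beta(\beta-1)>0$. If $\sigma>4$ and $\|u_{\ini}\|_{H^\sigma}\leqslant\delta\,\mathbf{Re}^{-2/3}$, then the perturbation is global, remains of its initial size, and exhibits inviscid damping and enhanced dissipation. The best exponent previously known on this domain was $\frac56$. Conversely, in every $H^\sigma$ there are perturbations of size at most $\mathbf{Re}^{-2/3}(\log\mathbf{Re})^{A_0}$ whose $L^2$ norm later exceeds this size by a positive power of $\mathbf{Re}$. In this sense the threshold index equals $\frac23$. The stability proof combines an endpoint inviscid damping estimate with a modified energy for inertial waves. The instability is produced by a chain of echoes.
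\end{abstract}
\end{frontmatter}

\tableofcontents

\section{Introduction}

\textit{1.1. Presentation of the problem.}
A viscous incompressible fluid in a frame rotating about the $z$-axis obeys the Navier-Stokes-Coriolis equations
\[
(NSC)\qquad \partial_t\mathbf V-\nu\Delta\mathbf V+\mathbf V\cdot\nabla\mathbf V+\beta e_3\times\mathbf V+\nabla\mathbf P=0,\qquad\nabla\cdot\mathbf V=0,
\]
where $\nu=\mathbf{Re}^{-1}$. We take $(x,y,z)\in\T\times\R\times\T$ with $\T=\R/2\pi\mathbb Z$. The Couette flow $(y,0,0)$ is a steady state, and $u=\mathbf V-(y,0,0)$ solves
\begin{equation}\label{eq:u}
\begin{cases}
\partial_tu+y\partial_xu+\mathbb Bu-\nu\Delta u+\nabla\Pi=-u\cdot\nabla u,\\
\nabla\cdot u=0,\qquad u(0)=u_{\ini},
\end{cases}
\qquad
\mathbb Bu=\begin{pmatrix}(1-\beta)u^2\\ \beta u^1\\0\end{pmatrix}.
\end{equation}
If the Bradshaw-Richardson number $B_\beta=\beta(\beta-1)$ is zero or negative, the linearized flow already undergoes lift-up or exponential growth for small $\nu$, see \cite[Theorem 1]{CDW}. We therefore assume that $B_\beta>0$, and we set $\alpha=\sqrt{B_\beta}$.

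The threshold problem of \cite{TTRD,BGM} asks for the smallest $\gamma$ such that perturbations of size $\nu^\gamma$ are stable. To give a meaning to lower bounds on $\gamma$, we say that $\gamma$ is \emph{admissible in $H^\sigma$} if there are $\delta,C>0$ such that, for all $\nu\in(0,1)$,
\begin{equation}\label{eq:adm}
\|u_{\ini}\|_{H^\sigma}\leqslant\delta\nu^\gamma
\quad\Longrightarrow\quad
u\text{ is global and }\sup_{t\geqslant0}\|u(t)\|_{L^2}\leqslant C\|u_{\ini}\|_{H^\sigma}.
\end{equation}
This is a weak requirement, and it does not depend on a choice of coordinates.

\textit{1.2. Background.}
Without rotation, Bedrossian, Germain and Masmoudi \cite{BGM} proved stability, allowing for the lift-up growth, for Sobolev data of size $\nu^{3/2}$. Wei and Zhang \cite{WZ} reached the size $\nu$.

For (NSC), Huang, Sun and Xu \cite{HSX} showed that rotation cancels the lift-up effect, and obtained $\gamma=1$ for $|\beta|\geqslant2$ and $\sigma>\frac92$. Coti Zelati, Del Zotto and Widmayer \cite{CDW} used dispersion to obtain $\gamma=\frac89$ for all $B_\beta>0$, for data which are also small in $W^{6,1}$ and have zero $(x,z)$-average. Li, Sun, Wang, Wei and Zhang \cite{LSWWZ} removed these two conditions and proved stability when $\|(1+\partial_z)u_{\ini}\|_{H^5}\leqslant\delta\nu^{5/6}$. To our knowledge this is the best result on $\T\times\R\times\T$. On $\T\times\R^2$, where dispersion is stronger, they reached every $\gamma>\frac23$ for data satisfying an additional $L^1$-type condition. They also put forward $\frac23$ as the natural conjectural bound.

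Recently Huang, Luo, Sun, Wu and Xu \cite{HLSWX} studied a different system on $\T\times\R\times\T$, the rotating Boussinesq equations with nonzero vertical stratification. For $B_\beta>\frac14$ and buoyancy frequency different from $\sqrt{B_\beta}$, they proved stability at the size $\nu^{2/3}(1+|\log\nu|)^{-1-a_0}$, $a_0>0$. Optimality results are known for some other models, for instance for an energy functional of the MHD equations \cite{K}. We know of no earlier lower bound on $\gamma$ for (NSC) with $B_\beta>0$.

\textit{1.3. Re-formulation of the equations.}
Let $U(t,x,y,z)=u(t,x+ty,y,z)$, $\nabla_L=(\partial_x,\partial_y-t\partial_x,\partial_z)$ and $\Delta_L=\nabla_L\cdot\nabla_L$. Then \eqref{eq:u} becomes
\begin{equation}\label{eq:U}
\partial_tU+\mathbb BU-\nu\Delta_LU+\nabla_L\Pi=-U\cdot\nabla_LU,\qquad\nabla_L\cdot U=0.
\end{equation}
We write $f_0$ for the $x$-average of $f$, and $f_{\neq}=f-f_0$. Note that $U_0=u_0$.

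\textit{1.4. Summary of main results.}

\begin{thm}[\textbf{The nonlinear stability}]\label{thm:stab}
Let $\sigma>4$ and $B_*>0$. There are $\delta,C>0$, depending only on $\sigma$ and $B_*$, with the following property. If $\nu\in(0,1)$, $B_\beta\geqslant B_*$, and $u_{\ini}$ is divergence-free with
\[
\|u_{\ini}\|_{H^\sigma}=\varepsilon\leqslant\delta\nu^{\frac23},
\]
then \eqref{eq:u} has a unique global solution in $C([0,\infty);H^\sigma)$, and
\begin{align}
\|u_0\|_{L^\infty H^\sigma}+\nu^{\frac12}\|\nabla u_0\|_{L^2H^\sigma}&\leqslant C\varepsilon,\label{eq:main0}\\
\|e^{\nu^{1/3}t}U_{\neq}\|_{L^\infty H^{\sigma-1}}+\nu^{\frac12}\|e^{\nu^{1/3}t}\nabla_LU_{\neq}\|_{L^2H^{\sigma-1}}&\leqslant C\varepsilon,\label{eq:main1}\\
\|\jb te^{\nu^{1/3}t}U^2_{\neq}\|_{L^\infty H^{\sigma-2}}&\leqslant C\varepsilon.\label{eq:main2}
\end{align}
\end{thm}

\begin{thm}[\textbf{The nonlinear instability}]\label{thm:inst}
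Let $B_\beta>0$, $\sigma\geqslant0$ and $0<\kappa<\frac1{24}$. There are $A_0=A_0(\sigma,\kappa)$ and $\nu_0=\nu_0(\beta,\sigma,\kappa)>0$ such that, for each $\nu\in(0,\nu_0)$, one can find $T\leqslant\nu^{-1/3}$ and a solution $u\in\bigcap_sC([0,T];H^s)$ of \eqref{eq:u} with
\[
\|u_{\ini}\|_{H^\sigma}\leqslant\nu^{\frac23}|\log\nu|^{A_0},
\qquad
\|u^2_{\neq}(T)\|_{L^2}\geqslant\nu^{\frac58+\kappa}.
\]
\end{thm}

Since $\frac58+\kappa<\frac23$, the two theorems give the following.

\begin{cor}[\textbf{The sharp threshold}]
Let $B_\beta>0$ and $\sigma>4$. An exponent $\gamma$ is admissible in $H^\sigma$ if and only if $\gamma\geqslant\frac23$.
\end{cor}

\begin{rem}
Theorem \ref{thm:stab} has no logarithmic loss. It needs neither an $L^1$ condition nor a condition on the $(x,z)$-average, and its constants are uniform for $|\beta|\geqslant2$.
\end{rem}

\begin{rem}
Instability here means that the bound in \eqref{eq:adm} fails by a power of $\nu$. We do not assert that these solutions become turbulent, and we say nothing about them after time $T$. Sizes between $\delta\nu^{2/3}$ and $\nu^{2/3}|\log\nu|^{A_0}$ are left undecided.
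\end{rem}

\textit{1.5. Brief comment of key ideas.}

\textit{1.5.1. Non-zero frequencies.}
As observed in \cite{LSWWZ}, the critical term is $U^2_{\neq}\,(\partial_y-t\partial_x)U_{\neq}$ with the first factor at high frequency. It is treated there with a logarithmic loss, since $U^2$ may decay almost as slowly as $|t-\eta/k|^{-1}$. We show that each Fourier coefficient of $U^2$ is nevertheless integrable in time, with a uniform bound (Lemma \ref{lem:S}). To use this, we take time norms before frequency norms, in the manner of Chemin and Lerner \cite{CL}.

\textit{1.5.2. Zero frequency.}
The exponent $\frac56$ in \cite{LSWWZ} comes from the Strichartz estimates for $u_0$. We use instead a cubic correction to the $H^\sigma$ energy. A correction of this type, with the same balance $\varepsilon^{3/2}\ll\nu$, appears in \cite{HLSWX}, where the analysis uses the stratification and a specially designed weight. For pure rotation we rely on two algebraic facts, which are visible in the helical variables of Waleffe \cite{W}. First, if a triad contains a $z$-independent mode, its energy flux is divisible by the phase. Second, by the identity \eqref{eq:virial}, no other triad is space-time resonant in the sense of \cite{GMS}.

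\textit{1.5.3. Instability.}
A field $(0,0,f(t,x,y))$, with $f$ a passive scalar, solves \eqref{eq:u} exactly and has no inviscid damping. Let $f$ have size $\varepsilon$ and $x$-frequencies $\pm1$. A wave of frequency $(k+1,L,1)$ acts on it near the time $L/(k+1)$ and excites the frequency $(k,L,1)$, which the Orr mechanism then amplifies. For the values of $k$ that we use, this echo gains a factor comparable to $\varepsilon L^2k^{-4}$, and $L$ can be nearly $\nu^{-1/3}$. A long chain of echoes therefore overcomes any Sobolev weight. Echo chains are known from the inviscid two-dimensional theory \cite{BM,DZ,DM} and from the Vlasov-Poisson equations \cite{B}. Here we have to follow the chain until it is larger than the field that drives it. We do so by a convergent expansion of the solution.

Section \ref{sec:pre} fixes the notation and section \ref{sec:lin} contains the linear estimates. Theorem \ref{thm:stab} is proved in sections \ref{sec:boot}--\ref{sec:zero}, and Theorem \ref{thm:inst} in section \ref{sec:inst}.

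\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Up to section \ref{sec:zero}, the constants in $\lesssim$ and $\approx$ depend only on $\sigma$ and $B_*$. Superscripts on vectors denote components, $\jb s=(1+|s|^2)^{1/2}$, and $s_\pm=\max\{\pm s,0\}$.

\subsection{Fourier analysis and multiplier}
Frequencies are $\xi=(k,\eta,l)\in\mathbb Z\times\R\times\mathbb Z$, and $\int d\xi$ includes the sums over $k$ and $l$. We normalize $f=\int\widehat fe^{i(kx+\eta y+lz)}d\xi$ and $\|f\|_{H^s}=\|\jb\xi^s\widehat f\|_{L^2}$. Put
\[
\mu=\eta-kt,\quad\xi_t=(k,\mu,l),\quad p=|\xi_t|^2,\quad h=\sqrt{k^2+l^2},\quad H=1+|k|+|l|.
\]
Our basic multiplier, which is related to those of \cite{BGM,HSX,HLSWX}, is
\begin{equation}\label{eq:w}
w(t,\xi)=H+\min_{0\leqslant s\leqslant t}|\eta-ks|=H+\tfrac12\big(|\eta|+|\eta-kt|-|k|t\big).
\end{equation}
We have $w\approx\jb\xi$ if $t=0$ or $k=0$, and $w\approx\min_{[0,t]}|\xi_s|$ if $h\neq0$.

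In convolutions we write $\xi=\xi'+\xi''$, and primes indicate evaluation at $\xi'$ or $\xi''$. The second formula in \eqref{eq:w} gives
\begin{equation}\label{eq:wsub}
w\leqslant w'+w''+t|k''|\,1_{\{k'k''<0\}}.
\end{equation}
Two Fourier coefficients $V'$ and $V''$ contribute to the nonlinearity at most $Q=|V''\cdot\xi'_t||V'|+|V'\cdot\xi''_t||V''|$, and
\begin{equation}\label{eq:Q}
Q\leqslant(h'+h'')|V'||V''|+|\xi'_t||V'||e_2\cdot V''|+|\xi''_t||e_2\cdot V'||V''|.
\end{equation}

\section{The linear stability}\label{sec:lin}
At a fixed frequency $\xi\neq0$, the forced linearization of \eqref{eq:U} is
\begin{equation}\label{eq:lin}
\dot V+\mathbb BV+\nu pV+i\widehat\Pi\,\xi_t=F,\qquad\xi_t\cdot V=0.
\end{equation}
Let $S(t,\tau):\xi_\tau^\perp\to\xi_t^\perp$ be its propagator for $\nu=0$, and let $\mathbb P_\tau$ be the orthogonal projection onto $\xi_\tau^\perp$. Then
\begin{equation}\label{eq:duh}
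V(t)=e^{-\nu\int_0^tp}S(t,0)V(0)+\int_0^te^{-\nu\int_\tau^tp}S(t,\tau)\mathbb P_\tau F(\tau)\,d\tau.
\end{equation}
As in \cite{HSX}, we use the unknowns $q=pV^2$ and $\omega=lV^1-kV^3$. Incompressibility gives
\begin{equation}\label{eq:norm}
h^2|V|^2=|\omega|^2+|q|^2/p,\qquad\text{so that}\qquad|V^2|\leqslant h|V|/|\xi_t|.
\end{equation}
Eliminating the pressure by means of $\xi_t\cdot\dot V=kV^2$, we find for $\nu=0$ that
\begin{equation}\label{eq:qw}
\begin{aligned}
\dot q&=-\beta l\omega+F_q,&F_q&=h^2F^2-\mu(kF^1+lF^3),\\
\dot\omega&=(\beta-1)l\,q/p+F_\omega,\qquad&F_\omega&=lF^1-kF^3.
\end{aligned}
\end{equation}

\subsection{Inviscid damping}

\begin{lem}\label{lem:S}
For $0\leqslant\tau\leqslant t$,
\begin{equation}\label{eq:S1}
|S(t,\tau)|\lesssim\frac{|\xi_\tau|}{\min_{[\tau,t]}|\xi_s|},\qquad w(t)|S(t,\tau)|\lesssim w(\tau).
\end{equation}
If $k\neq0$ and $v\in\xi_\tau^\perp$, then
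\begin{equation}\label{eq:S2}
\int_\tau^\infty|e_2\cdot S(t,\tau)v|\,dt\lesssim w(\tau)|v|.
\end{equation}
\end{lem}

\begin{proof}
If $h=0$, then $S$ is the identity. Let $h\neq0$, $V(t)=S(t,\tau)v$, and
\[
E=|\omega|^2+\frac{\beta-1}{\beta}\frac{|q|^2}p\approx h^2|V|^2.
\]
By \eqref{eq:qw}, $\dot E=-\frac{\beta-1}\beta\,\dot p\,p^{-2}|q|^2$. Thus $pE$ is nonincreasing while $\dot p\leqslant0$, and $E$ is nonincreasing while $\dot p\geqslant0$. This is the first bound in \eqref{eq:S1}. If $\dot p(\tau)\geqslant0$, the second follows from $w(t)\leqslant w(\tau)$. Otherwise $w(\tau)\approx|\xi_\tau|$ and $w(t)\approx\min_{[\tau,t]}|\xi_s|$, and it follows as well.

Now let $k\neq0$ and $\tau_1=\max\{\tau,\eta/k\}$. If $\tau<\tau_1$, then on $[\tau,\tau_1]$ we have $|q|\lesssim\sqrt{pE}(\tau)\lesssim hw(\tau)|v|$. Since $\int_\R dt/p=\pi/(|k|h)$, this interval contributes $O(w(\tau)|v|)$ to \eqref{eq:S2}. Put $E_1=E(\tau_1)^{1/2}$. By \eqref{eq:S1} we have $E_1\lesssim w(\tau)|v|$, so it remains to prove that
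\begin{equation}\label{eq:post}
\int_{\tau_1}^\infty\frac{|q|}p\,dt\lesssim E_1.
\end{equation}
If $l=0$, then $q$ is constant and $\int_{\tau_1}^\infty dt/p\lesssim p(\tau_1)^{-1/2}$, which gives \eqref{eq:post}.

If $l\neq0$, define $\theta$ by $h\sinh\theta=|k|(t-\eta/k)$, and set
\[
X=\frac q{\sqrt p},\qquad Y=-\frac{\beta l}{\alpha|l|}\,\omega,\qquad r=\frac{\alpha|l|}{|k|}.
\]
Then $|X|^2+|Y|^2\approx E$ and $|q|\,dt/p=|X|\,d\theta/|k|$, and \eqref{eq:qw} becomes a damped oscillator:
\begin{equation}\label{eq:osc}
X_\theta=rY-X\tanh\theta,\qquad Y_\theta=-rX.
\end{equation}
For $\theta\geqslant1$ we have $\tanh\theta\geqslant\frac34$. With $c=r/(2+2r^2)\leqslant\frac14$, this gives
\[
\frac d{d\theta}\big(|X|^2+|Y|^2-c\Rea X\bar Y\big)\leqslant-|X|^2-cr|Y|^2+c|X||Y|\leqslant-\frac34|X|^2-\frac{cr}2|Y|^2.
\]
Hence $(X,Y)$ decays exponentially at a rate $\gtrsim\min\{1,r^2\}$. Integrating from $\theta(\tau_1)\geqslant0$, we get $\int(|X|+|Y|)\,d\theta\lesssim(1+r^{-2})E_1$. For $r\leqslant1$, the first equation in \eqref{eq:osc} improves this to
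\[
\int|X|\,d\theta\lesssim E_1+r\int|Y|\,d\theta\lesssim r^{-1}E_1.
\]
In all cases the left side of \eqref{eq:post} is at most a constant times
\[
\frac{1+r^{-1}}{|k|}E_1=\Big(\frac1{|k|}+\frac1{\alpha|l|}\Big)E_1\lesssim E_1.\qedhere
\]
\end{proof}

\subsection{Enhanced dissipation}
Let $e_\nu(t)=e^{\nu^{1/3}t}$. For a fixed $\xi$ with $k\neq0$, and with time norms taken on $[0,T]$, define
\[
[V]=\|e_\nu wV\|_{L^\infty_t}+\nu^{\frac12}\big\|e_\nu|\xi_t|wV\big\|_{L^2_t}+\|e_\nu^{1/2}V^2\|_{L^1_t}.
\]

\begin{pro}\label{pro:lin}
Let $k\neq0$, and let $V$ solve \eqref{eq:lin} with $w|F|\leqslant F_1+F_2$, where $F_1,F_2\geqslant0$. Then
\[
[V]\lesssim D:=w(0)|V(0)|+\nu^{-\frac16}\|e_\nu F_1\|_{L^2_t}+\|e_\nu F_2\|_{L^1_t}.
\]
\end{pro}

\begin{proof}
By \eqref{eq:duh} and \eqref{eq:S1} we have $e_\nu w|V|\lesssim g$, where
\[
\dot g+\nu pg=\nu^{\frac13}g+e_\nu(F_1+F_2),\qquad g(0)=w(0)|V(0)|.
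\]
Since $\int_\tau^tp\geqslant(t-\tau)^3/12$, the propagator of this equation is $O(e^{-\nu^{1/3}(t-\tau)})$. Young's inequality gives $\|g\|_{L^2}\lesssim\nu^{-1/6}D$. Multiplying the equation by $g$, we obtain
\[
\|g\|_{L^\infty}^2+\nu\|\sqrt p\,g\|^2_{L^2}\lesssim D^2+D\|g\|_{L^\infty}.
\]
This bounds the first two terms of $[V]$. For the third, use $e_\nu^{1/2}(t)e^{-\nu\int_\tau^tp}\lesssim e_\nu^{1/2}(\tau)$ in \eqref{eq:duh}. Fubini's theorem and \eqref{eq:S2} then give the bound $w(0)|V(0)|+\|e_\nu^{1/2}(F_1+F_2)\|_{L^1}\lesssim D$.
\end{proof}

\section{The nonlinear stability: bootstrap argument}\label{sec:boot}
For fixed $\nu$, the system \eqref{eq:U} is uniformly parabolic on bounded time intervals. The usual energy method gives a unique maximal solution
\[
U\in C([0,T^*);H^\sigma)\cap L^2_{\rm loc}([0,T^*);H^{\sigma+1}).
\]
As $\sigma-1>\frac52$, the time $T^*$ can be finite only if $\|U\|_{H^{\sigma-1}}$ is unbounded; compare \cite{BGM,HSX}. Set $N=\sigma-1$. For $T<T^*$, define on $[0,T]$
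\[
\cX=\big\|\jb\xi^N[\widehat U]\big\|_{L^2_\xi(k\neq0)},\qquad
\cY=\|u_0\|_{L^\infty H^\sigma}+\nu^{\frac12}\|\nabla u_0\|_{L^2H^\sigma},\qquad\cZ=\cX+\cY.
\]
Since $U\in L^2H^{\sigma+1}$ and $\partial_tU\in L^2H^{\sigma-1}$, integration of $\partial_t|\widehat U|^2$ shows that $\jb\xi^\sigma\widehat U\in L^2_\xi C_t$. Thus $\cZ$ is finite and continuous in $T$, and $\cZ\lesssim\varepsilon$ at $T=0$.

\begin{pro}[Bootstrap step]\label{pro:boot}
There are $c_0,C_0>0$, depending only on $\sigma$ and $B_*$, such that $\cZ\leqslant c_0\nu^{2/3}$ implies
\[
\cZ\leqslant C_0\big(\varepsilon+\nu^{-\frac23}\cZ^2\big).
\]
\end{pro}

This is the sum of Propositions \ref{pro:nonzero} and \ref{pro:zero} below.

\begin{proof}[Proof of Theorem \ref{thm:stab}]
If $\delta$ is small, Proposition \ref{pro:boot} and continuity give $\cZ\leqslant2C_0\varepsilon$ for all $T<T^*$. Since $w\geqslant1$, it follows that $T^*=\infty$ and that \eqref{eq:main0} and \eqref{eq:main1} hold. For $k\neq0$ we have $\jb t\lesssim\jb\xi|\xi_t|$. Hence \eqref{eq:norm} gives $\jb t|\widehat U^2|\lesssim\jb\xi w|\widehat U|$, which proves \eqref{eq:main2}.
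\end{proof}

\section{Estimates on non-zero frequency velocity $U_{\neq}$}\label{sec:nonzero}
Let $\cN=U\cdot\nabla_LU-u_0\cdot\nabla u_0$. This collects the interactions which involve a non-zero frequency.

\begin{pro}\label{pro:nonzero}
We have $\cX\lesssim\varepsilon+\nu^{-2/3}\cZ^2$, and
\begin{equation}\label{eq:N0}
\big\|e_\nu^{1/2}\jb\xi^\sigma\widehat{\cN_0}\big\|_{L^2_\xi L^1_t}\lesssim\nu^{-\frac23}\cZ^2,\qquad
\|\cN_0\|_{L^1H^\sigma}\lesssim\nu^{-\frac56}\cZ^2.
\end{equation}
\end{pro}

\begin{proof}
Write $V'=\widehat U(\xi')$ and $V''=\widehat U(\xi'')$. Then $|\widehat\cN|\leqslant\int_{\mathcal R}Q\,d\xi''$, where
\[
\mathcal R=\{|\xi''|\leqslant|\xi'|,\ (k',k'')\neq(0,0)\}.
\]
By \eqref{eq:wsub},
\[
wQ\leqslant2(|\xi'_t|+|\xi''_t|)\,w'|V'|\,w''|V''|+t|k''|Q\,1_{\{k'k''<0\}}.
\]
In the last term we insert \eqref{eq:Q}. When $k''\neq0$ we have $t|k''|\lesssim\jb{\xi''}|\xi''_t|$. Using also \eqref{eq:norm}, we obtain
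\begin{gather*}
t|k''|(h'+h'')\lesssim\jb{\xi''}|\xi''_t|w'w'',\qquad
t|k''||e_2\cdot V''|\lesssim\jb{\xi''}w''|V''|,\\
t|k''||\xi''_t|\lesssim\jb t^2\jb{\xi''}w''.
\end{gather*}
Consequently $w|\widehat\cN|\lesssim F_1+F_2$, where
\begin{align*}
F_1&=\int_{\mathcal R}\jb{\xi''}(|\xi'_t|+|\xi''_t|)\,w'|V'|\,w''|V''|\,d\xi'',\\
F_2&=\jb t^2\int_{\mathcal R\cap\{k'k''<0\}}\jb{\xi''}\,|e_2\cdot V'|\,w''|V''|\,d\xi''.
\end{align*}
On $\mathcal R$ we have $\jb\xi\lesssim\jb{\xi'}$. Also $\|\jb\xi f\|_{L^1_\xi}\lesssim\|\jb\xi^Nf\|_{L^2_\xi}$, because $N>\frac52$.

For $F_1$ we apply Young's inequality at each time. We give the weight $e_\nu$ to a factor with non-zero $x$-frequency. The factor carrying $|\xi_t|$ is placed in $L^2_t$ and the other in $L^\infty_t$. Since $\jb\xi^Nw\approx\jb\xi^\sigma$ for $k=0$, this gives
\begin{equation}\label{eq:F1}
\|e_\nu\jb\xi^NF_1\|_{L^2_tL^2_\xi}\lesssim\nu^{-\frac12}\cZ^2.
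\end{equation}
For $F_2$ we integrate in time first. We have $\jb t^2\lesssim\nu^{-2/3}e_\nu^{1/2}$. Moreover $\|e_\nu^{1/2}e_2\cdot V'\|_{L^j_t}\leqslant[V']$ for $j=1,\infty$, and hence for $j=2$. The inequalities of Minkowski and Young give
\begin{equation}\label{eq:F2}
\|e_\nu\jb\xi^NF_2\|_{L^2_\xi L^j_t}\lesssim\nu^{-\frac23}\cX^2,\qquad j=1,2.
\end{equation}
The bound on $\cX$ now follows from Proposition \ref{pro:lin}, \eqref{eq:F1}, and \eqref{eq:F2} with $j=1$. Finally, $\|e_\nu^{-1/2}\|_{L^2_t}\leqslant\nu^{-1/6}$. So the first bound in \eqref{eq:N0} follows from \eqref{eq:F1} and \eqref{eq:F2} with $j=1$, and the second from \eqref{eq:F1} and \eqref{eq:F2} with $j=2$.
\end{proof}

\section{Energy estimates on zero frequency velocity $u_0$}\label{sec:zero}

\begin{pro}\label{pro:zero}
If $\cZ\leqslant c_0\nu^{2/3}$ with $c_0$ small, then $\cY\lesssim\varepsilon+\nu^{-2/3}\cZ^2$.
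\end{pro}

In this section $\xi=(0,\eta,l)$, and $\|\cdot\|$ is the $H^\sigma$ norm.

\subsection{The energy flux}
We symmetrize the system as in \cite{LSWWZ}. Let $v=(\frac\beta\alpha u_0^1,u_0^2,u_0^3)$ and $f=-(\frac\beta\alpha\cN_0^1,\cN_0^2,\cN_0^3)$. Then
\begin{equation}\label{eq:v}
\partial_tv+\alpha e_3\times v-\nu\Delta v+\nabla\Pi_0=-v\cdot\nabla v+f,\qquad\nabla\cdot v=0.
\end{equation}
For $\lambda=\pm|\xi|$, the two vectors $\mathbf n_\pm=2^{-1/2}(1,il/\lambda,-i\eta/\lambda)$ form an orthonormal basis of $\xi^\perp$, and $i\xi\times\mathbf n_\pm=\lambda\mathbf n_\pm$. Write $\widehat v=v_+\mathbf n_++v_-\mathbf n_-$. The Coriolis term is diagonal in this basis: it contributes $i\alpha\Omega v_\pm$ to $\partial_tv_\pm$, where $\Omega=l/\lambda$.

A \emph{triad} consists of three frequencies with $\xi_1+\xi_2+\xi_3=0$, each with a choice of sign. We write $r_j=|\xi_j|$, $\lambda_j=\pm r_j$ and $\phi_j=(1+\lambda_j^2)^\sigma$. The phase of the triad is
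\[
\Phi=\Omega_1+\Omega_2+\Omega_3.
\]
For a symbol $\mathfrak m$ and divergence-free fields $a,b,c$, set $\cT_{\mathfrak m}(a,b,c)=\int\mathfrak m\,a_1b_2c_3$. The integral runs over all triads, and $a_1=a_\pm(\xi_1)$, and so on.

Up to a gradient, $v\cdot\nabla v=\operatorname{curl}v\times v$. The nonlinearity therefore contributes
\[
-2\int\phi_1\lambda_2\det(\mathbf n_1,\mathbf n_2,\mathbf n_3)\,v_1v_2v_3=\cT_\Gamma(v,v,v)
\]
to $\frac d{dt}\|v\|^2$. Here the symmetrized symbol is
\begin{gather*}
\Gamma=-\frac{(\lambda_1+\lambda_2+\lambda_3)(l_1\eta_2-l_2\eta_1)}{6\sqrt2\,\lambda_1\lambda_2\lambda_3}\,\mathsf D,\\
\mathsf D=\phi_1(\lambda_2-\lambda_3)+\phi_2(\lambda_3-\lambda_1)+\phi_3(\lambda_1-\lambda_2).
\end{gather*}
Suppose that $r_1\geqslant r_2\geqslant r_3$ and $\Gamma\neq0$. Then at least two of the $l_j$ are non-zero, so $r_1\approx r_2\geqslant1$. The identity $\mathsf D=(\phi_1-\phi_2)(\lambda_2-\lambda_3)+(\phi_3-\phi_2)(\lambda_1-\lambda_2)$ and its permutations give
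\begin{equation}\label{eq:D}
|\mathsf D|\lesssim r_1^{2\sigma}|\lambda_i-\lambda_j|\qquad(i\neq j).
\end{equation}
Furthermore $|l_1\eta_2-l_2\eta_1|\leqslant r_1r_3$, and
\[
|\lambda_1-\lambda_2||\lambda_1+\lambda_2+\lambda_3|\leqslant r_1^2-r_2^2+2r_1r_3\leqslant4r_1r_3.
\]
Hence
\begin{equation}\label{eq:Gam}
|\Gamma|\lesssim r_1^{2\sigma}r_3.
\end{equation}

\subsection{The resonant interactions}

\begin{lem}\label{lem:tri}
Let $\sigma>4$ and $0<\vartheta\leqslant1$. For each choice of signs and all $g_j\geqslant0$,
\[
\int_{r_1\geqslant r_2\geqslant r_3}\frac{|\Gamma|}{\vartheta+|\Phi|}\,\frac{g_1(\xi_1)g_2(\xi_2)g_3(\xi_3)}{r_1^{2\sigma+1}\jb{r_3}^\sigma}\lesssim\vartheta^{-\frac12}\prod_{j=1}^3\|g_j\|_{L^2}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: one of the $l_j$ vanishes.} Let $\{a,b,c\}=\{1,2,3\}$ and $l_c=0$. Then
\[
|\Phi|=\frac{|l_a||\lambda_a-\lambda_b|}{r_ar_b},\qquad|l_1\eta_2-l_2\eta_1|=|l_a|r_c.
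\]
By \eqref{eq:D}, $|\Gamma|\lesssim r_1^{2\sigma+1}|\Phi|$. The kernel is therefore $O(\jb{r_3}^{-\sigma})$, and Young's inequality applies.

\emph{Step 2: transversality.} From now on all $l_j\neq0$. We restrict to $r_1\approx K$ and $r_3\approx M$, with dyadic $K\geqslant M\geqslant1$. Assume in this step that $|\Phi|\leqslant c_*M^{-3}$, where $c_*$ is a small absolute constant.

We claim that $|\Omega_j|\gtrsim M^{-1}$ for all $j$. Since $|\Omega_j|\geqslant1/r_j$, this is clear for $j=3$, and for all $j$ if $r_2\leqslant8r_3$. Let $r_2>8r_3$. As $|\Phi|\leqslant|\Omega_3|/2$, we have $\max\{|\Omega_1|,|\Omega_2|\}\geqslant|\Omega_3|/4$. Thus
\[
\max\{|l_1|,|l_2|\}\geqslant\frac{r_2|l_3|}{4r_3}\geqslant2|l_3|.
\]
Since $l_1+l_2=-l_3$, both $|l_1|$ and $|l_2|$ are at least $r_2/(8r_3)$. This proves the claim.

The group velocity $c_j=\partial_\eta\Omega_j=-l_j\eta_j/\lambda_j^3$ satisfies $\eta_jc_j=\Omega_j^3-\Omega_j$. Moreover $|\Omega_j|\leqslant1$, and the polynomial $\sum\Omega_j^3-3\Omega_1\Omega_2\Omega_3$ is divisible by $\Phi$. Using $\sum\eta_j=0$, we find
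\begin{equation}\label{eq:virial}
\eta_1(c_1-c_2)+\eta_3(c_3-c_2)=3\Omega_1\Omega_2\Omega_3+O(|\Phi|).
\end{equation}
For $c_*$ small, the right side has modulus $\gtrsim M^{-3}$. Hence
\begin{equation}\label{eq:trans}
|c_i-c_2|\gtrsim K^{-1}M^{-3}\qquad\text{for }i=1\text{ or }i=3.
\end{equation}

\emph{Step 3: summation.} Fix $l_1,l_2,l_3$ and use $(\eta_1,\eta_3)$ as coordinates, so that $\partial_{\eta_i}\Phi=c_i-c_2$. For $i=1,3$, let $\mathcal A_i$ be the set where \eqref{eq:trans} holds. Fix the coordinate other than $\eta_i$. For $a\neq0$, the equation $\Omega_i+\Omega_2=a$ implies
\[
(a^2-\Omega_i^2-\Omega_2^2)^2=4\Omega_i^2\Omega_2^2.
\]
After multiplication by $r_i^4r_2^4$, this is a polynomial equation in $\eta_i$ with leading term $a^4\eta_i^8$. So $\Phi$ takes almost every value at most eight times, and a change of variables gives
\[
\int_{\mathcal A_i}\frac{d\eta_i}{(\vartheta+|\Phi|)^2}\lesssim\frac{KM^3}\vartheta.
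\]
On the remaining set we have $|\Phi|>c_*M^{-3}$, so that $\int(\vartheta+|\Phi|)^{-2}d\eta_3\lesssim M^7$ there.

On each of the three sets we apply the Cauchy-Schwarz inequality, pairing the kernel with the function of the fixed coordinate. This yields
\[
\iint\frac{g_1g_2g_3}{\vartheta+|\Phi|}\,d\eta_1d\eta_3\lesssim\big(\vartheta^{-\frac12}K^{\frac12}M^{\frac32}+M^{\frac72}\big)\prod_j\|g_j(\cdot,l_j)\|_{L^2_\eta}.
\]
The sum over the $l_j$ costs $M^{1/2}$, because $|l_3|\lesssim M$. By \eqref{eq:Gam}, the rest of the kernel is $O(K^{-1}M^{1-\sigma})$. Finally, for $\sigma>4$,
\[
\sum_{K\geqslant M\geqslant1}\big(\vartheta^{-\frac12}K^{-\frac12}M^{3-\sigma}+K^{-1}M^{5-\sigma}\big)\lesssim\vartheta^{-\frac12}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{pro:zero}}
Take $\vartheta=\nu^{2/3}$ and $R=\nu^{-1/6}$. Define
\[
\mathfrak b=\frac{\Gamma\,1_{\{\max r_j\leqslant R\}}}{\vartheta-i\alpha\Phi},\qquad
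\Gamma_>=\Gamma\,1_{\{\max r_j>R\}},\qquad
\mathcal E=\|v\|^2+\Rea\cT_{\mathfrak b}(v,v,v).
\]
In Lemma \ref{lem:tri} we have $r_1\approx r_2\geqslant1$. The extra derivative can therefore be placed on either of the two highest frequencies, or on both. Writing $g_{\leqslant R}$ for the part of $g$ with $|\xi|\leqslant R$, we obtain
\begin{equation}\label{eq:Tb}
\begin{aligned}
|\cT_{\mathfrak b}(v,v,v)|&\lesssim\nu^{-\frac13}\|v\|\|\nabla v\|^2,\\
|\cT_{\mathfrak b}(g,v,v)|&\lesssim\nu^{-\frac13}\|g_{\leqslant R}\|\|v\|\|\nabla v_{\leqslant R}\|\leqslant\nu^{-\frac12}\|g\|\|v\|^2.
\end{aligned}
\end{equation}
In particular $\mathcal E\approx\|v\|^2$. By \eqref{eq:Gam} and Young's inequality,
\[
|\cT_{\Gamma_>}(v,v,v)|\lesssim R^{-2}\|v\|\|\nabla v\|^2.
\]
Let $\mathbb P$ be the Leray projection. Since $\Gamma+i\alpha\Phi\mathfrak b=\Gamma_>+\vartheta\mathfrak b$, equation \eqref{eq:v} gives
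\begin{align*}
\dot{\mathcal E}+2\nu\|\nabla v\|^2={}&\Rea\cT_{\Gamma_>+\vartheta\mathfrak b}(v,v,v)+2\jb{v,f}_{H^\sigma}\\
&+3\Rea\cT_{\mathfrak b}\big(\nu\Delta v-\mathbb P(v\cdot\nabla v)+\mathbb Pf,v,v\big).
\end{align*}
We have $\|\Delta v_{\leqslant R}\|\leqslant R\|\nabla v\|$ and $\|v\cdot\nabla v\|\lesssim\|v\|\|\nabla v\|$. So by \eqref{eq:Tb} the right side is at most
\[
C\big(\nu^{\frac13}\|v\|+\nu^{-\frac13}\|v\|^2\big)\|\nabla v\|^2+C\nu^{-\frac12}\|v\|^2\|f\|+2|\jb{v,f}_{H^\sigma}|.
\]
As $\|v\|\lesssim c_0\nu^{2/3}$, the first term is at most $\nu\|\nabla v\|^2$. By \eqref{eq:N0}, the time integral of the second is $O(\nu^{-4/3}\cZ^4)$.

For the third term, note that \eqref{eq:v} gives $|\widehat v(t)|\leqslant|\widehat v(0)|+\int_0^t(|\widehat{v\cdot\nabla v}|+|\widehat f|)\,d\tau$. Hence
\[
\|e_\nu^{-1/2}\jb\xi^\sigma\widehat v\|_{L^2_\xi L^\infty_t}
\lesssim\varepsilon+\|e_\nu^{-1/2}v\cdot\nabla v\|_{L^1H^\sigma}+\|\jb\xi^\sigma\widehat f\|_{L^2_\xi L^1_t}
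\lesssim\varepsilon+\nu^{-\frac23}\cZ^2.
\]
Pairing this with the first bound in \eqref{eq:N0}, we get
\[
\int_0^T|\jb{v,f}_{H^\sigma}|\,dt\lesssim\big(\varepsilon+\nu^{-\frac23}\cZ^2\big)\nu^{-\frac23}\cZ^2.
\]
Altogether $\cY^2\lesssim(\varepsilon+\nu^{-2/3}\cZ^2)^2$. This proves Proposition \ref{pro:zero}, and with it Theorem \ref{thm:stab}.\qed

\section{The nonlinear instability}\label{sec:inst}
Fix $\beta,\sigma,\kappa$ as in Theorem \ref{thm:inst}. Constants may now depend on these parameters. We take $\nu$ small, and $o(1)$ refers to $\nu\to0$, uniformly in all other variables.

\subsection{Choice of the initial data}
Set $\rho=|\log\nu|$ and $A=25(\sigma+1)/\kappa$. Define
\begin{gather*}
L=\frac{\nu^{-1/3}}\rho,\qquad K_0=\lceil\rho^{3/4}\rceil,\qquad J=\Big\lfloor\frac{\kappa\log L}{24\log\rho}\Big\rfloor,\qquad K_1=K_0+J,\qquad T=\frac L{K_0},\\
\Lambda=\rho^{A+7},\qquad\varepsilon_P=\rho^AL^{-2},\qquad\varepsilon_V=\Lambda^{-K_1}L^{-\frac{15}8-\kappa}.
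\end{gather*}
For small $\nu$,
\begin{equation}\label{eq:par}
K_1\leqslant\rho,\qquad\rho^{12J}\leqslant L^{\kappa/2},\qquad\Lambda^J\geqslant L^{\sigma+1},\qquad\Lambda^{K_0}=L^{o(1)}.
\end{equation}
Let $\chi\geqslant0$ be smooth, even and supported in $[-1,1]$, with $\int\chi=1$. We take $u_{\ini}=P_{\ini}+V_{\ini}$, where the only non-zero Fourier coefficients are
\begin{gather*}
\widehat P_{\ini}(\mp1,\eta,0)=\pm i\varepsilon_P\chi(\eta)e_3,\qquad
\widehat V_{\ini}\big(\pm(K_1,\eta,1)\big)=\varepsilon_V\chi(\eta-L)\,\mathbf a(\eta),\\
\mathbf a(\eta)=\frac{(-K_1\eta,\ K_1^2+1,\ -\eta)}{(K_1^2+1)(K_1^2+\eta^2+1)}.
\end{gather*}
These fields are real, smooth and divergence-free. The vector $\mathbf a$ corresponds to $q=1$ and $\omega=0$. By \eqref{eq:par},
\begin{equation}\label{eq:size}
\|u_{\ini}\|_{H^\sigma}\lesssim\varepsilon_P+\varepsilon_VL^\sigma\lesssim\nu^{\frac23}\rho^{A+2}.
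\end{equation}

Let $P$ and $V_1$ be the solutions of the linearization of \eqref{eq:U} with data $P_{\ini}$ and $V_{\ini}$. Then $\widehat P=e^{-\nu\int_0^tp}\widehat P_{\ini}$ and $P\cdot\nabla_LP=0$. Let $\cB(V,W)$ be the solution of the linearized equation with zero data and force $-V\cdot\nabla_LW-W\cdot\nabla_LV$. We seek the solution in the form
\begin{equation}\label{eq:series}
U=P+\sum_{n\geqslant1}V_n,\qquad V_n=\cB(P,V_{n-1})+\frac12\sum_{a+b=n}\cB(V_a,V_b)\quad(n\geqslant2).
\end{equation}
The Fourier support of $V_n$ lies in
\[
\Sigma_n=\{|k|\leqslant n\rho,\ |l|\leqslant n,\ |\eta-Ll|\leqslant n\},
\]
and that of $P$ lies in $\Sigma_1$. For $\xi\in\Sigma_n$ and $t\leqslant T$ we have $H\lesssim n\rho$ and $|\xi_t|\lesssim HL+n$.

\subsection{Convergence of the expansion}
Let $m_n=\min\{w/H,\,1+L/n\}\geqslant1$. For a function $V(t)\in\xi_t^\perp$ on $[0,T]$, put $G=e^{-nt/L}m_n|V|$ and
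\[
[V]_n=\|G\|_{L^\infty_t}+\frac nL\|G\|_{L^1_t}+\nu^{\frac12}\big\||\xi_t|G\big\|_{L^2_t}.
\]

\begin{lem}\label{lem:linn}
Solutions of \eqref{eq:lin} satisfy $[V]_n\lesssim m_n(0)|V(0)|+\|e^{-nt/L}m_nF\|_{L^1_t}$.
\end{lem}

\begin{proof}
We claim that $m_n(t)|S(t,\tau)|\lesssim m_n(\tau)e^{n(t-\tau)/(2L)}$. If $m_n(\tau)=w(\tau)/H$, this follows from the second bound in \eqref{eq:S1}. Otherwise $m_n(\tau)=1+L/n$. The first bound in \eqref{eq:S1} gives $|S(t,\tau)|\lesssim1+H(t-\tau)/w(t)$. Thus $m_n(t)|S(t,\tau)|\lesssim1+L/n+(t-\tau)$, and the claim holds again.

By \eqref{eq:duh}, $G\lesssim g$, where $\dot g+(\nu p+\frac n{2L})g=e^{-nt/L}m_n|F|$ and $g(0)=G(0)$. The lemma follows by integrating this equation against $1$ and against $g$.
\end{proof}

The next lemma shows that certain interactions are weaker than an echo. This is what allows $\sum V_n$ to become larger than $P$.

\begin{lem}\label{lem:bil}
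Let $a\geqslant b\geqslant1$, $n=a+b$, $\xi'\in\Sigma_a$ and $\xi''\in\Sigma_b$. If $V'(t)\perp\xi'_t$ and $V''(t)\perp\xi''_t$, then
\[
\|e^{-nt/L}m_n(\xi)Q\|_{L^1_t}\lesssim b^3\rho^6\,\mathsf C\,[V']_a[V'']_b,
\]
where $\mathsf C=L^{7/4}$ if $k'k''\geqslant0$, or $l'l''>0$, or $l'+l''=0$, and $\mathsf C=L^2$ in all other cases.
\end{lem}

\begin{proof}
\emph{Step 1: the second component.} For $\xi\in\Sigma_n$, let $G_2=e^{-nt/L}m_n|V^2|$. We claim that
\begin{equation}\label{eq:G2}
\|G_2\|_{L^1_t}\lesssim\min\{\rho H,L/n\}[V]_n\lesssim\rho\min\{H,L^{\frac12}\}[V]_n.
\end{equation}
The bound by $L/n$ is part of the definition of $[V]_n$, and it implies the bound by $\rho H$ if $n>L/2$. Let $n\leqslant L/2$. By \eqref{eq:norm}, it suffices to check that $\int_0^Th|\xi_t|^{-1}dt\lesssim\rho H$. If $k\neq0$, this follows from $|\xi_t|\geqslant\jb{t-\eta/k}$. If $k=0$, it follows from $|\eta|\geqslant L|l|/2$. The second inequality in \eqref{eq:G2} uses $H\lesssim n\rho$.

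\emph{Step 2: the estimate with the input weights.} Normalize $[V']_a=[V'']_b=1$. We show that
\begin{equation}\label{eq:step2}
\|e^{-nt/L}m_a(\xi')m_b(\xi'')Q\|_{L^1_t}\lesssim b\rho^4L\min\{H',L^{\frac12}\}.
\end{equation}
The first term of \eqref{eq:Q} contributes $\lesssim a\rho\|G'\|_{L^1}\leqslant\rho L$. For the third, use $|\xi''_t|\lesssim b\rho L$ and apply \eqref{eq:G2} to $V'$. For the second, note that $\|G_2''\|_{L^1\cap L^\infty}\lesssim b\rho^2$. We then have the two bounds
\begin{align*}
\big\||\xi'_t|G'G''_2\big\|_{L^1}&\lesssim H'L\|G''_2\|_{L^1}+a\|G'\|_{L^1}\lesssim b\rho^2H'L,\\
\big\||\xi'_t|G'G''_2\big\|_{L^1}&\leqslant\nu^{-\frac12}\|G''_2\|_{L^2}\lesssim b\rho^2(\rho L)^{\frac32}.
\end{align*}
This proves \eqref{eq:step2}.

\emph{Step 3: comparison of the weights.} Let $\mathsf r=\sup_tm_n(\xi)/(m_a(\xi')m_b(\xi''))$. It remains to show that
\begin{equation}\label{eq:step3}
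\mathsf r\min\{H',L^{\frac12}\}\lesssim b^2\rho^2\,\mathsf C/L.
\end{equation}
We always have $\mathsf r\leqslant1+L/n$ and $H'\lesssim n\rho$. This gives \eqref{eq:step3} with $\mathsf C=L^2$. It also settles every case with $n>L/2$, so assume $n\leqslant L/2$. We shall use $H'\leqslant HH''$ and $H''\lesssim b\rho$.

Suppose that $k'k''\geqslant0$ or $l'l''>0$. We claim that $w\lesssim b\rho(w'+w'')$. If $k'k''\geqslant0$, this is \eqref{eq:wsub}. If $k'k''<0<l'l''$, one of the two input frequencies has $kl<0$. For that frequency $k\eta<0$ and $|\eta|\geqslant L/2$, so its weight $w$ is at least $L/2$. Since $t|k''|\leqslant b\rho L$, the claim follows from \eqref{eq:wsub} again. Consequently
\[
\frac wH\lesssim b^2\rho^2\max\Big\{\frac{w'}{H'},\frac{w''}{H''}\Big\}.
\]
As $L/n\leqslant\min\{L/a,L/b\}$, we get $\mathsf r\lesssim b^2\rho^2$, which gives \eqref{eq:step3}.

Suppose finally that $l=0$. Then $w\leqslant H+n$, so $\mathsf r\leqslant1+\min\{n/H,L/n\}$. Therefore
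\[
\mathsf r\min\{H',L^{\frac12}\}\leqslant L^{\frac12}+\min\{nH'',L^{\frac32}/n\}\lesssim b\rho L^{\frac34}.\qedhere
\]
\end{proof}

Put $\varpi(0)=L^2$, and $\varpi(l)=L^{7/4+|l|/8}$ for $l\neq0$. Then
\begin{equation}\label{eq:varpi}
\mathsf C\,\varpi(l'+l'')\leqslant\varpi(l')\varpi(l'').
\end{equation}
This is immediate if $l'l''\geqslant0$. If $l'l''<0$ and $l\neq0$, use $|l|\leqslant|l'|+|l''|-2$. If $l'=-l''\neq0$, the left side is $L^{15/4}=\varpi(1)^2$.

For fields with Fourier support in $\Sigma_n$, define
\[
\|V\|_n=\big\|\Lambda^{|k|}\varpi(l)[\widehat V]_n\big\|_{L^1_\xi\cap L^2_\xi}.
\]
Lemmas \ref{lem:linn} and \ref{lem:bil}, together with \eqref{eq:varpi} and Young's inequality, give
\begin{equation}\label{eq:BB}
\|V_1\|_1\lesssim L^{-\kappa},\qquad\|\cB(V,W)\|_{a+b}\lesssim b^3\rho^6\|V\|_a\|W\|_b\quad(a\geqslant b).
\end{equation}
Interaction with $P$ preserves $l$ and changes $|k|$ by one. Write $\cB(P,V)=\cD V+\cU V$, where $\cD$ lowers $|k|$ (the case $k'k''<0$) and $\cU$ raises it (the case $k'k''\geqslant0$). We have $\|[\widehat P]_1\|_{L^1_\xi}\lesssim\varepsilon_P$. So Lemma \ref{lem:bil} with $b=1$ gives
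\begin{equation}\label{eq:DU}
\begin{aligned}
\|\cD V\|_n&\lesssim\rho^6L^2\varepsilon_P\Lambda^{-1}\|V\|_{n-1}=\rho^{-1}\|V\|_{n-1},\\
\|\cU V\|_n&\lesssim\rho^6L^{\frac74}\varepsilon_P\Lambda\|V\|_{n-1}\leqslant L^{-\frac15}\|V\|_{n-1}.
\end{aligned}
\end{equation}

\begin{pro}\label{pro:series}
The series \eqref{eq:series} converges in $C([0,T];H^s)$ for every $s$, and its sum solves \eqref{eq:U}. Moreover,
\begin{equation}\label{eq:err}
\big\|(\widehat U-\widehat{\cD^JV_1})(T,K_0,\cdot,1)\big\|_{L^2_\eta}\lesssim\rho^6\Lambda^{-K_0}L^{-\frac{15}8-2\kappa}.
\end{equation}
\end{pro}

\begin{proof}
Let $x_n=\|V_n\|_n$. By \eqref{eq:BB} and \eqref{eq:DU},
\[
x_n\leqslant o(1)x_{n-1}+C\rho^6\sum_{a+b=n,\ a\geqslant b}b^3x_ax_b.
\]
We have $\rho^6x_1=o(1)$, and $\sum b^{-2}a^{-5}\lesssim n^{-5}$ over the same range. Induction gives $x_n\leqslant2^{1-n}n^{-5}x_1$. On $[0,T]$ we have $|\widehat V_n|\leqslant e^{n/K_0}[\widehat V_n]_n$, and on $\Sigma_n$ we have $|\xi|\lesssim nL$. Hence the series converges absolutely in each $C([0,T];H^s)$, and its sum solves \eqref{eq:U}.

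Now let $y_n=\|V_n-\cD^{n-1}V_1\|_n$. Then $y_1=0$, and the same estimates give
\[
y_n\leqslant\tfrac14y_{n-1}+C\big(L^{-\frac15-\kappa}+\rho^6L^{-2\kappa}\big)2^{-n}.
\]
Thus $y_n\lesssim\rho^6L^{-2\kappa}2^{-n}$. Among $P$ and the fields $\cD^{n-1}V_1$, only $\cD^JV_1$ has a component with $(k,l)=(K_0,1)$. The weight at that frequency is $\Lambda^{K_0}L^{15/8}$. Summing $e^{n/K_0}y_n$ over $n$ gives \eqref{eq:err}.
\end{proof}

\subsection{The echo chain}
We now bound $\cD^JV_1$ from below. A \emph{path} is a sequence $(\eta_k)_{K_0\leqslant k\leqslant K_1}$ with $|\eta_{K_1}-L|\leqslant1$ and with all increments $\zeta_k=\eta_k-\eta_{k+1}$ in $[-1,1]$. Let $p_k$ be the symbol $p$ at the frequency $(k,\eta_k,1)$, and let $t_k=\eta_k/k$. Then
\begin{equation}\label{eq:tk}
t_k\approx L/k,\qquad t_k-t_{k+1}\approx L/k^2,\qquad\rho k^{-\frac32}=o(1).
\end{equation}
On $[0,L]$, let $W_k$ solve \eqref{eq:lin} with $\nu=0$ at the frequency $(k,\eta_k,1)$, as follows. The function $W_{K_1}$ has data $\mathbf a(\eta_{K_1})$ and no force. For $k<K_1$, the function $W_k$ has zero data and force
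\begin{gather}
F=\theta_k\Big(W_{k+1}+\big((t+\zeta_k)W^2_{k+1}-W^1_{k+1}\big)e_3\Big),\label{eq:force}\\
\theta_k(t)=\exp\Big(-\nu\int_0^t\big(p_{k+1}+1+(\zeta_k+\tau)^2-p_k\big)d\tau\Big).\nonumber
\end{gather}
All the $W_k$ are real. Since $\nu\rho^2L^3=o(1)$, we have $\frac12\leqslant\theta_k\leqslant2$.

Up to the factor $\varepsilon_P\chi(\zeta_k)$, the expression \eqref{eq:force} is the force produced by $\widehat P(t,-1,\zeta_k,0)$, with the viscous factors removed from the unknowns. By linearity,
\begin{equation}\label{eq:paths}
\int_\R\widehat{\cD^JV_1}(T,K_0,\eta,1)\,d\eta=\varepsilon_V\varepsilon_P^J\int e^{-\nu\int_0^Tp_{K_0}}\,W_{K_0}(T)\,d\mathfrak p,
\end{equation}
where $d\mathfrak p=\chi(\eta_{K_1}-L)\prod_k\chi(\zeta_k)\,d\eta_{K_0}\cdots d\eta_{K_1}$ is a probability measure on paths.

\begin{lem}\label{lem:echo}
There is a constant $C_1$ with the following property. For every path there are real numbers $z_k$ with
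\begin{equation}\label{eq:gain}
z_{K_1}=1,\qquad\frac{z_k}{(\beta-1)z_{k+1}}\approx\frac{L^2}{k^4}\quad\text{(in particular, this ratio is positive)},
\end{equation}
such that the unknowns $q_k,\omega_k$ of $W_k$ satisfy, for $t\in[0,L]$ and $s=t-t_k$,
\begin{align}
|q_k-z_k|&\leqslant\tfrac12|z_k|\qquad\text{if }|s|\leqslant k,\label{eq:ha}\\
|q_k|&\leqslant C_1|z_k|\Theta_k,\qquad\Theta_k=1+k^{-\frac32}s_+,\label{eq:hb}\\
|\omega_k|+|q_k|/\sqrt{p_k}&\leqslant|z_k|\big(\jb s^{-\frac12}+k^{-\frac32}1_{\{s>0\}}\big).\label{eq:hc}
\end{align}
\end{lem}

\begin{proof}
We omit the index $k$. By \eqref{eq:qw},
\begin{equation}\label{eq:volt}
q(t)=q^\circ(t)-B_\beta\int_0^t(t-\tau)\frac qp\,d\tau,\qquad
\omega(t)=\omega^\circ(t)+(\beta-1)\int_0^t\frac qp\,d\tau,
\end{equation}
where
\[
q^\circ(t)=q(0)+\int_0^t\big(F_q-\beta(t-\tau)F_\omega\big)d\tau,\qquad\omega^\circ(t)=\int_0^tF_\omega\,d\tau.
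\]
Define $z=q^\circ(t_k)$.

\emph{Step 1: reduction to $q^\circ$ and $\omega^\circ$.} Suppose that, for a constant $C_2\geqslant1$,
\begin{equation}\label{eq:free}
|q^\circ|\leqslant C_2|z|\ \ (s\leqslant0),\qquad
|q^\circ-z|\leqslant L^{-\frac34}|s||z|\ \ (s\geqslant-k),\qquad
|\omega^\circ|\leqslant L^{-\frac34}|z|.
\end{equation}
We show that \eqref{eq:ha}--\eqref{eq:hc} then hold with $C_1=2C_2$. We have $p\geqslant k^2\jb s^2$ and $t-\tau\leqslant s_++(t_k-\tau)_+$. By \eqref{eq:tk},
\[
\int_0^t\frac\Theta p\,d\tau\lesssim\frac{\jb s^{-1}+1_{\{s>0\}}}{k^2},\qquad
\int_0^t(t-\tau)\frac\Theta p\,d\tau\lesssim\frac{\rho+s_+}{k^2}=o(1)\Theta(t).
\]
So the integral operator in the first equation of \eqref{eq:volt} has norm $o(1)$ with respect to $\sup|q|/\Theta$. By \eqref{eq:free}, $|q^\circ|\leqslant C_2|z|\Theta$. Hence $|q-q^\circ|\leqslant o(1)|z|\Theta$, which gives \eqref{eq:ha} and \eqref{eq:hb}. The second equation of \eqref{eq:volt} now gives
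\[
|\omega|+|q|/\sqrt p\lesssim C_1|z|\big(L^{-\frac34}+k^{-1}\jb s^{-1}+k^{-2}1_{\{s>0\}}\big).
\]
Since $|s|\leqslant L$, this implies \eqref{eq:hc} for small $\nu$.

\emph{Step 2: the gain in one echo.} For $k=K_1$ we have $q^\circ=1$ and $\omega^\circ=0$, so \eqref{eq:free} holds. Let $k<K_1$, and assume \eqref{eq:ha}--\eqref{eq:hc} at the index $k+1$. We mark quantities at that index with a tilde, and we display every dependence on $C_1$. Put
\[
Z=L^2k^{-4}|\tilde z|,\qquad\psi=\theta_k\,t\,\tilde q/\tilde p,\qquad
\tilde E=|\tilde\omega|+|\tilde q|/\sqrt{\tilde p}\approx k|W_{k+1}|.
\]
By \eqref{eq:force}, $F=\psi e_3+O(\tilde E/k)$. Therefore
\begin{equation}\label{eq:Fq}
F_q=-\mu\psi+O\big((k+|\mu|)\tilde E\big),\qquad F_\omega=-k\psi+O(\tilde E),
\end{equation}
where $\mu(\tau)=k(t_k-\tau)$. We have $0\leqslant\mu\lesssim L$ on $[0,t_k]$, and $\mu\lesssim L/k$ on $[t_{k+1},t_k]$. So \eqref{eq:hc} and \eqref{eq:tk} give
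\[
\int_0^{t_k}(k+\mu)\tilde E\,d\tau\lesssim|\tilde z|\big(L^{\frac32}+L^2k^{-\frac92}\big)=o(1)Z.
\]
For $\tau\leqslant t\leqslant t_k$ we have $0\leqslant k(t-\tau)\leqslant\mu(\tau)$, with equality on the right when $t=t_k$. Thus
\begin{equation}\label{eq:z}
z=(\beta-1)\int_0^{t_k}\mu\psi\,d\tau+o(1)Z,\qquad
\sup_{t\leqslant t_k}|q^\circ|\lesssim\int_0^{t_k}\mu|\psi|\,d\tau+o(1)Z.
\end{equation}
On the window $|\tilde s|\leqslant k+1$ we have $\tau\approx\mu\approx L/k$ and $\tilde q/\tilde z\in[\frac12,\frac32]$. The integral of $1/\tilde p$ over it is comparable to $k^{-2}$. So on this window $\mu\psi$ has the sign of $\tilde z$, and $\int\mu|\psi|\approx Z$.

On the rest of $[0,t_k]$ we use \eqref{eq:hb}, together with $\tau\lesssim L/k$ and $\mu\lesssim L/k+k\tilde s_-$. The integral of $\mu|\psi|$ over that set is at most a constant times
\[
C_1|\tilde z|\frac L{k^3}\Big(\frac Lk\big(k^{-1}+\rho k^{-\frac32}\big)+k\rho\Big)=o(1)C_1Z.
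\]
With \eqref{eq:z}, this proves \eqref{eq:gain} and the first bound in \eqref{eq:free}. Once $\nu$ is small, the constants obtained, including $C_2$, do not depend on $C_1$. We may therefore fix $C_1=2C_2$ for all $k$.

\emph{Step 3: the remaining bounds in \eqref{eq:free}.} By \eqref{eq:Fq}, \eqref{eq:hb} and \eqref{eq:hc},
\[
|\omega^\circ|\leqslant\int_0^L|F_\omega|\,d\tau\lesssim C_1L|\tilde z|.
\]
For $s\geqslant-k$ we have $\tilde s\gtrsim L/k^2$. Hence $|\psi|\lesssim C_1|\tilde z|$ and $|F_q|\lesssim C_1\rho L|\tilde z|$ there. Finally $\dot q^\circ=F_q-\beta\omega^\circ$, and $|\tilde z|\lesssim\rho^4L^{-2}|z|$ by \eqref{eq:gain}. The last two bounds in \eqref{eq:free} follow, and the induction is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inst}}
For every path, $|\eta_{K_0}-L|\leqslant J+1\leqslant\rho$. Thus $|T-t_{K_0}|\leqslant K_0$ and $p_{K_0}(T)\lesssim\rho^2$. By \eqref{eq:gain} and \eqref{eq:ha}, the number $W^2_{K_0}(T)=q_{K_0}(T)/p_{K_0}(T)$ has the sign of $(\beta-1)^J$ for every path, and
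\[
|W^2_{K_0}(T)|\gtrsim\rho^{-2}(L^2\rho^{-5})^J.
\]
Note that $\varepsilon_PL^2\rho^{-5}=\Lambda\rho^{-12}$. The integrand on the left of \eqref{eq:paths} is supported in $|\eta-L|\leqslant\rho$. So the Cauchy-Schwarz inequality and \eqref{eq:par} give
\[
\big\|e_2\cdot\widehat{\cD^JV_1}(T,K_0,\cdot,1)\big\|_{L^2_\eta}
\gtrsim\rho^{-3}\varepsilon_V(\Lambda\rho^{-12})^J
\geqslant\rho^{-3}\Lambda^{-K_0}L^{-\frac{15}8-\frac32\kappa}.
\]
For small $\nu$ this dominates the error \eqref{eq:err}. The change of variables from $u$ to $U$ preserves $L^2$ norms, and $\Lambda^{K_0}=L^{o(1)}$. We conclude that
\[
\|u^2_{\neq}(T)\|_{L^2}\geqslant L^{-\frac{15}8-2\kappa}\geqslant\nu^{\frac58+\kappa}.
\]
Together with \eqref{eq:size}, this proves the theorem with $A_0=A+3$.\qed

\end{document}
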